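\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\dot H^{s_c}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Scattering without a threshold for the energy-supercritical, focusing Hartree and cubic Schr\"odinger equations in the radial case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a radial solution of the focusing Hartree equation with Newtonian kernel in dimension $d\geq7$, or of the focusing cubic Schr\"odinger equation in dimension $d\geq5$, is global and scatters whenever its critical Sobolev norm stays bounded. The bound may be arbitrarily large, and all energy-supercritical dimensions are covered.
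\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{equ}
\left\{\begin{aligned}
iu_t+\Delta u&=-F(u) &&\text{in } \R\times\R^d,\\
u(0)&=u_0 &&\text{in } \R^d,
\end{aligned}\right.
\end{equation}
for a complex-valued function $u$. Here $F(u)=\Phi u$, and $\Phi=\Phi(u)$ is one of the two potentials
\[
\begin{array}{llll}
\mathrm{(H)}&\Phi=(-\Delta)^{-1}|u|^2=c_d\,|x|^{2-d}*|u|^2,\quad&d\geq7,\quad&\alpha=2,\\[2pt]
\mathrm{(S)}&\Phi=|u|^2,&d\geq5,&\alpha=1.
\end{array}
\]
Case (H) is the focusing Hartree, or Schr\"odinger--Poisson, equation. Case (S) is the focusing cubic Schr\"odinger equation. Solutions are understood in the Duhamel sense,
\begin{equation}\label{duh}
u(t)=e^{i(t-t_0)\Delta}u(t_0)+i\int_{t_0}^te^{i(t-t')\Delta}F(u(t'))\,dt'.
\end{equation}

The number $\alpha$ is the scaling exponent. The map $u\mapsto\lambda^\alpha u(\lambda^2t,\lambda x)$ preserves the equation and the norm of $\Hc$, where
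\[
s_c=\frac d2-\alpha\geq\frac32 .
\]
The dimensions above are exactly those for which $s_c>1$, that is, for which \eqref{equ} is energy-supercritical.

Small data in $\Hc$ give global solutions which scatter: for some $u_+\in\Hc$,
\[
\big\|u(t)-e^{it\Delta}u_+\big\|_{\Hc}\to0\quad\text{as } t\to+\infty .
\]
For large data the lifespan supplied by the local theory is not a function of the norm. Even a solution which stays bounded in $\Hc$ could therefore concentrate at a point, or remain localized forever.

The method of Kenig and Merle \cite{KM} reduces such questions to the exclusion of a minimal solution which does not radiate. Miao, Xu and Zhao \cite{MXZ} carried it out for radial solutions of the focusing, energy-critical Hartree equation, whose kernel $|x|^{-4}$ is the Newtonian one when $d=6$. Li, Miao and Zhang \cite{LMZ} removed the symmetry assumption; see \cite{MMRZ,SZ} for recent theorems of the same kind. In the focusing case all these works require the solution to lie below a ground state. This restriction is necessary, since the ground state does not scatter. It is also what makes the virial identity coercive.

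When $s_c>1$, Pohozaev's identity rules out standing waves in $H^{s_c}$, and one expects that there is no threshold at all. For radial focusing wave equations this was proved by Duyckaerts, Kenig and Merle \cite{DKM} and by Dodson and Lawrie \cite{DL}. Their channels of energy rely on finite speed of propagation. For Schr\"odinger equations, results of this type are known with the defocusing sign \cite{KV2,MMZ}, where Morawetz estimates are coercive. With the focusing sign, Merle and Rapha\"el \cite{MR} proved that the critical norm of a radial $H^1$ blow-up solution diverges when $0<s_c<1$. For $s_c>1$ there are blow-up constructions \cite{MRR} and blow-up criteria \cite{DR}, but we know of no earlier result showing that bounded solutions of arbitrary size scatter. We prove this for radial solutions of \eqref{equ}.

\begin{theorem}\label{main}
Assume {\rm(H)} or {\rm(S)}. Let $u_0\in\Hc(\R^d)$ be radial, and let $[0,T_+)$ be the forward lifespan of the solution $u$. If
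\begin{equation}\label{bdd}
\sup_{0\leq t<T_+}\|u(t)\|_{\Hc}<\infty,
\end{equation}
then $T_+=+\infty$ and $u$ scatters in $\Hc$.
\end{theorem}

\begin{corollary}\label{cor}
Assume {\rm(H)} or {\rm(S)}, and let $u$ be a radial solution in $\Hc$.
\begin{enumerate}
\item[$(1)$] If $T_+<\infty$, then $\limsup_{t\to T_+}\|u(t)\|_{\Hc}=\infty$.
\item[$(2)$] If $\{u(t):0\leq t<T_+\}$ is precompact in $\Hc$ modulo scaling, then $u=0$. In particular, no nonzero radial solution is periodic or quasi-periodic in time.
\end{enumerate}
\end{corollary}

Hypothesis \eqref{bdd} cannot be dropped, because Schwartz data of negative energy blow up. Our proof does not cover nonradial data or other nonlinearities.

The main ingredient is a virial identity of third order which is coercive for functions of any size. It comes from functionals of the form
\begin{equation}\label{J}
\int_{\R^d}|x|^a\Big(\im\big(\overline{iu_t}\,u_r\big)-\Psi\,\im(\bar uu_r)\Big)dx ,\qquad r=|x|,
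\end{equation}
where the weight $\Psi$ depends on the solution. For $\Psi=\frac12|u|^2$ the expression in parentheses is one of the conserved densities of the one-dimensional cubic equation \cite{ZS}. Weights depending on the solution are familiar from interaction Morawetz estimates \cite{CKSTT,PV}. Our contribution is a choice of $a$ and $\Psi$ for which the derivative of \eqref{J} is strictly positive (Proposition \ref{coer}).

We use the following notation. We write $X\lesssim Y$ for $X\leq CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. The constants may depend on $d$ and on the bounds assumed for the solution. The letters $M,N$ denote numbers in $2^{\mathbb Z}$. The Littlewood--Paley operator $P_{\leq N}$ has a smooth radial symbol, equal to $1$ for $|\xi|\leq N$ and to $0$ for $|\xi|\geq2N$. We set $P_N=P_{\leq N}-P_{\leq N/2}$ and $u_N=P_Nu$, and define $u_{\leq N}$, $u_{>N}$ likewise. It is convenient to put
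\[
\|f\|_{[\kappa]}=\|f\|_{L^{d/\kappa}(\R^d)},\qquad\text{and to define $p$ by}\quad \frac dp=\alpha-\frac14 .
\]
The dispersive estimate then reads
\begin{equation}\label{disp}
\|e^{it\Delta}f\|_{[d/2-\vartheta]}\lesssim|t|^{-\vartheta}\|f\|_{[d/2+\vartheta]},\qquad0\leq\vartheta\leq d/2 .
\end{equation}
We also use Strauss's inequality $|f(x)|\lesssim|x|^{-(d-1)/2}\|f\|_{H^1}$ for radial $f$ \cite{St}.

The overall scheme is that of \cite{KM,MXZ}. Section 2 contains the local theory, and Section 3 the virial identities and their coercivity. In Section 4 we construct a smooth critical element. We minimize among weak limits, in the spirit of \cite{RS}, and then use the double Duhamel argument of \cite{CKSTT,Tao} as developed by Killip and Visan \cite{KV1,KV2}. In Section 5 we show that this element cannot exist.

\section{The Cauchy problem and weak limits}

We have $F(u)=\mathcal T(u,u,u)$ with $\mathcal T(f_1,f_2,f_3)=f_3\,(-\Delta)^{1-\alpha}(f_1\bar f_2)$. The H\"older and Hardy--Littlewood--Sobolev inequalities give
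\begin{equation}\label{tri}
\|\mathcal T(f_1,f_2,f_3)\|_{[\kappa]}\lesssim\prod_{i=1}^3\|f_i\|_{[\kappa_i]},\qquad\kappa=\kappa_1+\kappa_2+\kappa_3+2-2\alpha,
\end{equation}
whenever two of the $\kappa_i$ lie in $[\alpha-\frac14,\alpha+\frac14]$ and the remaining one lies in $[\frac d2-1,\frac d2]$. By considering Fourier supports,
\begin{equation}\label{tel}
P_NF(u)=P_N\big(F(u)-F(u_{\leq N/16})\big)=\sum_{M\geq N/8}P_N\big(F(u_{\leq M})-F(u_{\leq M/2})\big).
\end{equation}
Each difference in the sum consists of three terms $\mathcal T$, with one argument $u_M$ and two arguments among $u_{\leq M}$, $u_{\leq M/2}$.

For a time interval $I$, let
\[
\|u\|_{X(I)}=\|u\|_{L^8_t(I;L^p_x)},\qquad
\|u\|_{Z(I)}^2=\sum_NN^{2s_c}\|u_N\|^2_{L^\infty_t(I;L^2_x)\cap L^2_t(I;L_x^{2d/(d-2)})}.
\]
By the Bernstein and Littlewood--Paley inequalities, $\|u\|_{X(I)}\lesssim\|u\|_{Z(I)}$.

\begin{proposition}[Local well-posedness]\label{lwp}
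Each $u_0\in\Hc$ generates a unique maximal solution which belongs to $C(I;\Hc)\cap Z(I)$ for all compact subintervals $I$ of its lifespan. Small data give global solutions with $\|u\|_{Z(\R)}\lesssim\|u_0\|_{\Hc}$. If $\|u\|_{X([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters.
\end{proposition}

\begin{proof}
The endpoint Strichartz estimate \cite{KT} bounds a solution of the linear equation in $L^\infty_tL^2_x\cap L^2_tL_x^{2d/(d-2)}$ by its data in $L^2$ and its forcing term in $L^2_tL_x^{2d/(d+2)}$. Let $u=f+g$ be any splitting, and insert it in the two low-frequency arguments in \eqref{tel}. We apply \eqref{tri} with $f$ in $X$, with $g$ in $L^\infty_tL_x^{d/\alpha}$, and with $u_M$ in the admissible Strichartz space of time exponent $4$, $\frac83$ or $2$. Since $s_c>0$, summation in $M$ and $N$ gives
\begin{equation}\label{nl}
\Big\|\int_{t_0}^te^{i(t-t')\Delta}F(u)\,dt'\Big\|_{Z(I)}\lesssim\big(\|f\|_{X(I)}+\|g\|_{L^\infty_t(I;L^{d/\alpha}_x)}\big)^2\|u\|_{Z(I)} .
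\end{equation}
For $F(u)-F(v)$ the same argument gives the bound $(\|u\|_X+\|v\|_X)(\|u\|_Z+\|v\|_Z)\|u-v\|_Z$. So \eqref{duh} can be solved by contraction on any interval on which the free evolution is small in $X$. If $\|u\|_{X([0,T_+))}$ is finite, we subdivide $[0,T_+)$ and use \eqref{nl} with $g=0$. This shows that $u\in Z([0,T_+))$ and that $e^{-it\Delta}u(t)$ converges in $\Hc$ as $t\to T_+$, which proves the last assertion.
\end{proof}

We measure concentration by the scale-invariant quantities
\[
b(t,N)=N^{-1/4}\|u_N(t)\|_{L^p},\qquad b^*(t,N)=\sup_M\min\Big(\frac MN,\frac NM\Big)^{1/8}b(t,M),
\]
and add a subscript when the function has to be specified. By Bernstein's inequality,
\[
N^{-\alpha}\|u_N(t)\|_{L^\infty}\lesssim b(t,N)\lesssim N^{s_c}\|u_N(t)\|_{L^2}.
\]
The \emph{rescaling of $u$ at $(t_0,N_0)$} is the function $N_0^{-\alpha}u(t_0+N_0^{-2}t,N_0^{-1}x)$.

\begin{lemma}[Concentration]\label{conc}
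Suppose that \eqref{bdd} holds and $\|u\|_{X([0,T_+))}=\infty$. Then there are $t_n\to T_+$ and $N_n$ with $\inf_nb(t_n,N_n)>0$. If $T_+<\infty$, we may take $N_n\to\infty$.
\end{lemma}

\begin{proof}
We use the refined Sobolev inequality \cite{GMO},
\[
\|g\|_{L^{d/\alpha}}\lesssim\|g\|_{\Hc}^{2\alpha/d}\Big(\sup_NN^{-\alpha}\|g_N\|_{L^\infty}\Big)^{1-2\alpha/d}.
\]
Suppose the conclusion fails. If $T_+=\infty$, take $f=0$ and $g=u$. If $T_+<\infty$, take $f=u_{\leq N_0}$ and $g=u_{>N_0}$ with $N_0$ large, and note that $\|f\|_{X(I)}\lesssim|I|^{1/8}N_0^{1/4}$. In both cases the first factor in \eqref{nl} is as small as we wish on some interval $[T,T_+)$. Hence $u\in Z([T,T_+))$, a contradiction.
\end{proof}

\begin{definition}[Weak solution]
A \emph{weak solution} on an interval $I$ is a bounded, weakly continuous map from $I$ to the radial functions in $\Hc$ which satisfies \eqref{duh} after application of any $P_N$.
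\end{definition}

In the rest of this section, all weak solutions are bounded in $\Hc$ by one fixed number $A$. We set
\[
x_N=\sup_{t\in I}\|u_N(t)\|_{L^2},\qquad y_N=\sum_{M\geq N/8}x_M\lesssim N^{-s_c}.
\]

\begin{lemma}\label{basic}
A weak solution satisfies
\begin{gather}
\|P_NF(u(t))\|_{L^2}\lesssim N^2y_N,\qquad|b(t,N)-b(t',N)|\lesssim N^2|t-t'|,\label{lip}\\
N^{-1/4}\|e^{i\tau\Delta}P_NF(u(t))\|_{L^p}\lesssim N^2(1+N^2|\tau|)^{-3/2}\,b^*(t,N)^2 .\label{dec}
\end{gather}
If $x_N\lesssim N^cy_N$ for all $N\leq1$ and some $c>0$, then $\sum_Nx_N<\infty$ and $\|u(t)\|_{L^2}$ is constant.
\end{lemma}

\begin{proof}
By \eqref{tri} and Sobolev embedding, $\|F(u)-F(u_{\leq N/16})\|_{[d/2+2]}\lesssim y_N$. Bernstein's inequality gives the first bound in \eqref{lip}. It follows that $\|\partial_tu_N\|_{L^2}\lesssim N^{2-s_c}$, which gives the second.

For $M\geq N/16$ we have $\|u_{\leq M}\|_{L^p}\lesssim M^{1/4}(M/N)^{1/8}b^*(t,N)$. So \eqref{tri} and \eqref{tel} yield
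\begin{equation}\label{ser}
\|P_NF(u)\|_{[\frac{d+3}2]}\lesssim\sum_{M\geq N/8}M^{\frac12-s_c}(M/N)^{\frac14}\,b^*(t,N)^2\lesssim N^{\frac12-s_c}\,b^*(t,N)^2 .
\end{equation}
If $N^2|\tau|\leq1$, we obtain \eqref{dec} by passing through $L^2$ with Bernstein's inequality. Otherwise we use \eqref{disp} with $\vartheta=\frac32$ and then Bernstein's inequality, which applies because $\alpha-\frac14\leq\frac{d-3}2$.

Under the last hypothesis, a bound $x_N\lesssim N^{-\sigma}$ for $N\leq1$, with $\sigma>0$, improves to $x_N\lesssim N^{c-\sigma}$. Starting from $\sigma=s_c$, we reach $\sum x_N<\infty$ in finitely many steps. Then $u\in L^\infty_tH^1$, and $u_t\in L^\infty_tH^{-1}$ by \eqref{tri}. This justifies the usual proof of mass conservation.
\end{proof}

\begin{lemma}[Weak compactness]\label{cpt}
Let $u_n$ be weak solutions on closed intervals $I_n$, whose endpoints converge in $[-\infty,\infty]$ to those of a closed interval $I$. Along a subsequence there is a weak solution $v$ on $I$ such that, whenever $I_n\ni t_n\to t\in I$,
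\[
u_n(t_n)\rightharpoonup v(t)\ \text{in }\Hc,\qquad b_{u_n}(t_n,N)\to b_v(t,N),\qquad P_NF(u_n(t_n))\rightharpoonup P_NF(v(t))\ \text{in }L^2 .
\]
\end{lemma}

\begin{proof}
The first convergence follows from the bound on $\partial_tP_Nu_n$ and the Arzel\`a--Ascoli theorem. By Strauss's inequality, $P_N$ is compact from radial $L^2$ to $L^p$. This gives the second convergence. Since $\|P_Nu_n\|_{L^p}\lesssim N^{1/4}$, it also shows that $P_{\leq M}u_n(t_n)$ converges strongly in $L^p$. Thus in each term of \eqref{tel} two arguments converge strongly and one converges weakly. The series converges uniformly by \eqref{ser}, and the third convergence follows. We may then pass to the limit in \eqref{duh}.
\end{proof}

\begin{lemma}[Persistence of concentration]\label{pers}
Given $\eta,L>0$, there is $\eta'>0$ with the following property. If a weak solution satisfies $b(t,N)\geq\eta$, and $|t'-t|\leq LN^{-2}$, then $b(t',N')\geq\eta'$ for some $N'\approx_{\eta,L}N$.
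\end{lemma}

\begin{proof}
Since $b$ is bounded, it suffices to bound $b^*(t',N)$ from below. If this were impossible, rescaling and Lemma \ref{cpt} would give a weak solution $v$ on a compact interval with $v(0)\neq0$ and $v(t')=0$. By \eqref{duh} with $t_0=t'$ and \eqref{lip}, it would satisfy $x_N\lesssim N^2y_N$. Lemma \ref{basic} would then give $\|v(0)\|_{L^2}=\|v(t')\|_{L^2}=0$, a contradiction.
\end{proof}

\section{Virial identities and variational estimates}

In this section $u$ is radial and belongs to $H^\infty=\bigcap_kH^k$. We write
\[
D=r\partial_r,\qquad f\cdot g=\operatorname{Re}(\bar fg),\qquad\av f=\int_0^\infty f\,r^{d-1}dr,
\]
and
\[
\rho=|u|^2,\qquad j=\im(\bar uu_r),\qquad H=-\Delta-\Phi,\qquad z=Hu .
\]
The equation is $iu_t=z$. Time derivatives are always evaluated by means of the equation, so that they are functions of $u$ at a fixed time. Thus
\begin{equation}\label{mass}
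\rho_t=2\im(\bar uz)=-2\Big(j_r+\frac{d-1}rj\Big),\qquad\text{and in case (H)}\quad\Phi_t=-2\int_r^\infty j\,dr' .
\end{equation}
In case (S) with $d=5$ we shall also use
\begin{equation}\label{ndef}
n=\int_r^\infty\rho\,\frac{dr'}{r'},\qquad n_t=\frac{2j}r-10\int_r^\infty j\,\frac{dr'}{r'^2}.
\end{equation}
In case (H), Newton's theorem gives $0\leq-D\Phi\leq(d-2)\Phi\lesssim r^{2-d}$. Together with Strauss's inequality, this shows that in both cases
\begin{equation}\label{ptw}
\rho\lesssim r^{-2\alpha},\qquad\Phi\lesssim(1+r)^{-3},\qquad|D\Phi|\,|u|\lesssim r^{-2}(|u|+|Du|),
\end{equation}
uniformly on bounded subsets of $H^\infty$.

\begin{lemma}[Virial identities]\label{vir}
Let $u\in C^1_tH^\infty$ be a radial solution. Let $\psi\in C_0^\infty(0,\infty)$ and $\Psi(t,r)$ be real and smooth. Then
\[
\frac d{dt}\av{\psi\im(\bar zu_r)}=\cI_\psi,\qquad\frac d{dt}\av{\psi\Psi j}=\cM_\psi[\Psi],
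\]
where
\begin{align*}
\cI_\psi&=\Big\langle2\psi'|z|^2+(2\psi'\Phi+\psi\Phi_r)\,z\cdot u-\Big(\psi''-\frac{d-1}r\psi'+\frac{d-1}{r^2}\psi\Big)z\cdot u_r-\psi\Phi_tj\Big\rangle,\\
\cM_\psi[\Psi]&=\Big\langle2\psi\Psi\,z\cdot u_r+\Big((\psi\Psi)_r+\frac{d-1}r\psi\Psi\Big)z\cdot u+\psi\Psi_tj\Big\rangle .
\end{align*}
\end{lemma}

\begin{proof}
The second identity follows from $j_t=2z\cdot u_r-(z\cdot u)_r$. For the first, $z_t=-iHz-\Phi_tu$ gives
\[
\partial_t\im(\bar zu_r)=Hz\cdot u_r-z\cdot z_r-\Phi_tj .
\]
We have $\av{\psi Hz\cdot u_r}=\av{z\cdot H(\psi u_r)}$. From $H(u_r)=z_r-\frac{d-1}{r^2}u_r+\Phi_ru$ and $-u_{rr}=z+\frac{d-1}ru_r+\Phi u$ we get
\[
H(\psi u_r)=\psi z_r+2\psi'z+(2\psi'\Phi+\psi\Phi_r)u-\Big(\psi''-\frac{d-1}r\psi'+\frac{d-1}{r^2}\psi\Big)u_r .
\]
The two terms $\psi\,z\cdot z_r$ cancel, and the identity follows.
\end{proof}

We want to take $\psi=r^a$ with $a\geq1$. Set
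\[
\cN_a'(u)=\av{r^{a-3}|u_r|^2+r^{a-5}|u|^2},\qquad\cN_a(u)=\av{r^{a-1}|z|^2}+\cN'_a(u).
\]
We call $\Psi$ an \emph{admissible weight} if it is a real linear combination of $\Phi$ and $r^{-2}$, and also of $n$ when $d=5$ and $a=2$.

\begin{lemma}\label{dom}
Let $\Psi$ be admissible and $|\psi|+|D\psi|+|D^2\psi|\lesssim r^a$. Then the integrands of $\cI_\psi$ and $\cM_\psi[\Psi]$ are dominated by a function $G$, independent of $\psi$, with $\av G\lesssim\cN_a(u)$.
\end{lemma}

\begin{proof}
For the terms without time derivatives, use \eqref{ptw} and $n\lesssim r^{-2}$. In case (S), $r|\Phi_tj|\leq2\rho|z||Du|\lesssim r^{-2}|z||Du|$. In case (H), Hardy's inequality and \eqref{mass} give
\begin{equation}\label{hardyj}
\av{r^a|\Phi_tj|}\lesssim\av{r^{a+1}j^2}\lesssim\cN_a'(u).
\end{equation}
In the same way, $\av{r^2|n_tj|}\lesssim\av{rj^2}\lesssim\cN_2'(u)$ when $d=5$.
\end{proof}

We abbreviate $\cI=\cI_{r^a}$ and $\cM=\cM_{r^a}$. Explicitly,
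\begin{align}
\cI&=\Big\langle r^{a-1}\Big(2a|z|^2+(2a\Phi+D\Phi)\,z\cdot u+(a-1)(d-1-a)\frac{z\cdot Du}{r^2}-r\Phi_tj\Big)\Big\rangle,\label{Ia}\\
\cM[\Psi]&=\Big\langle r^{a-1}\Big(2\Psi\,z\cdot Du+\big((d-1+a)\Psi+D\Psi\big)z\cdot u+r\Psi_tj\Big)\Big\rangle.\label{Ma}
\end{align}

\begin{proposition}[Coercivity at any size]\label{coer}
Assume {\rm(H)} or {\rm(S)}. There are $a\in[1,d)$ and an admissible weight $\Psi$, with coefficients independent of $u$, such that
\[
\cI-\cM[\Psi]>0
\]
for every nonzero radial $u\in H^\infty$ with $\cN_a(u)<\infty$.
\end{proposition}

\begin{proof}
The hypothesis implies that $r^{(d+a-5)/2}u$ belongs to $H^2(\R)$ as a function of $\log r$. With the decay of $\Phi$, this shows that the integrations by parts below produce no boundary terms. For a radial weight $w$ we have
\begin{align}
\av{w\,z\cdot u}&=\av{w|u_r|^2-\tfrac12\rho\,\Delta w-w\Phi\rho},\label{P1}\\
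-2\av{w\,z\cdot Du}&=\av{\big((d-2)w-Dw\big)|u_r|^2+w\Phi\,D\rho}.\label{P2}
\end{align}
We write $X\equiv X'$ if $X-X'$ is a multiple of $\cM[r^{-2}]$ with a coefficient independent of $u$. Such a multiple can be absorbed in $\Psi$.

In case (S), the real part of $\rho\,\bar zDu=(\bar zu)(\bar uDu)$ and \eqref{mass} give
\[
2\rho\,z\cdot Du=D\rho\,(z\cdot u)+r\rho_tj,\qquad\av{r^a\rho_tj}=-(d-1-a)\av{r^{a-1}j^2}.
\]
Consequently
\begin{equation}\label{cubic}
\begin{aligned}
\cI-\tfrac12\cM[\rho]=\Big\langle r^{a-1}\Big(&2a|z|^2+\frac{3a-d+1}2\,\rho\,z\cdot u\\
&+(a-1)(d-1-a)\frac{z\cdot Du}{r^2}+2(d-1-a)j^2\Big)\Big\rangle .
\end{aligned}
\end{equation}

\medskip\noindent{\bf Case 1: (S) with $d\geq6$.} Take $a=\frac{d-1}3\geq\frac53$, which removes the second term of \eqref{cubic}. Put $\tilde u=Du+2(a-1)u$ and
\[
h=\av{r^{a-3}z\cdot u},\quad h'=\av{r^{a-3}z\cdot Du},\quad R=\av{r^{a-5}\rho},\quad K_0=\av{r^{a-5}|\tilde u|^2}.
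\]
Then $\av{r^{a-5}u\cdot\tilde u}=0$, so that $K:=\av{r^{a-3}|u_r|^2}=K_0+4(a-1)^2R$. By \eqref{P1} and \eqref{P2},
\[
h=K-2(a-1)(a-3)R-\av{r^{a-3}\rho^2},\qquad-2h'=(2a+2)K-(2a-1)\av{r^{a-3}\rho^2}.
\]
Since $\cM[r^{-2}]=2h'+2(2a-1)h$, we have $h'\equiv-(2a-1)h$ and $\av{r^{a-3}z\cdot\tilde u}\equiv-h$. Moreover,
\begin{equation}\label{poh}
(2a-1)h\equiv-2h'-(2a-1)h=3K_0+cR,\qquad c=2(a-1)(2a-3)(a+1)>1 .
\end{equation}
Let $\lambda_0=\sqrt{(a-1)c}$, $\lambda_1=\sqrt{3(a-1)}$ and $g=(a-1)(2a-1)$. We apply $|z|^2\geq2z\cdot Y-|Y|^2$ with $Y=r^{-2}(\lambda_0u-\lambda_1\tilde u)$. By \eqref{cubic} and \eqref{poh},
\begin{align*}
\frac1{2a}\Big(\cI-\tfrac12\cM[\rho]\Big)&\geq2\lambda_0h-2\lambda_1\av{r^{a-3}z\cdot\tilde u}-(a-1)(cR+3K_0)+(a-1)h'\\
&\equiv\frac{2(\lambda_0+\lambda_1-g)}{2a-1}\,(3K_0+cR).
\end{align*}
The last expression is positive. Indeed $(a-1)(7-2a)\leq\frac{25}8$, and therefore
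\[
(\lambda_0+\lambda_1)^2-g^2=(a-1)\big(3+2\sqrt{3c}-(a-1)(7-2a)\big)>0 .
\]

\medskip\noindent{\bf Case 2: (S) with $d=5$.} Take $a=2$ and $\Psi=\frac12\rho+n-r^{-2}$. We use the variable $s=\log r$, denote $\partial_s$ by a dot, and integrate with respect to $ds$. Set
\[
v=ru,\quad\varrho=|v|^2,\quad\nu=r^2n\geq0,\quad J=r^3j,\quad\ell=r^4\int_r^\infty j\,\frac{dr'}{r'^2},\quad\zeta=-\ddot v+(2-\varrho)v .
\]
Then
\[
r^3z=\zeta-\dot v,\qquad\dot\nu=2\nu-\varrho,\qquad\dot\ell=4\ell-J,\qquad r^4n_t=2J-10\ell .
\]
From \eqref{cubic} and \eqref{Ma} we obtain
\[
\cI-\cM[\Psi]=\int\Big(4|\zeta-\dot v|^2+(\zeta-\dot v)\cdot\big(4\dot v-2\nu\dot v-2\dot\nu v\big)+2J^2+10\ell J\Big).
\]
Now $\int\zeta\cdot\dot v=0$ and $\int\ell J=4\int\ell^2$. Using $\varrho=2\nu-\dot\nu$ and $\int\nu\dot\nu=\int\nu^2\dot\nu=0$, we also find
\begin{align*}
-2\int\nu\,(\zeta-\dot v)\cdot\dot v&=\int\Big((2\nu-\dot\nu)|\dot v|^2+2\dot\nu\varrho-\tfrac12\dot\nu\varrho^2\Big)
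=\int\Big(\varrho|\dot v|^2-2\dot\nu^2+\tfrac12\dot\nu^2(\varrho+2\nu)\Big),\\
2\int\dot\nu\,v\cdot\dot v&=\int\dot\nu\dot\varrho=2\int\dot\nu^2 .
\end{align*}
Adding these identities gives a sum of squares:
\[
\cI-\cM[\Psi]=\int\Big(2|\zeta|^2+\tfrac12|2\zeta-\dot\nu v|^2+\varrho|\dot v|^2+\nu\dot\nu^2+2J^2+40\ell^2\Big).
\]
It is positive unless $v=0$.

\medskip\noindent{\bf Case 3: (H).} Take $a=3$. Let $m=-D\Phi\geq0$, so that $Dm+(d-2)m=r^2\rho$. Define
\begin{gather*}
K=\av{|u_r|^2},\qquad U=\av{\Phi\rho}=\av{r^{-2}m^2},\qquad Q=\av{r^2\rho^2},\qquad K_1=\av{m|Du|^2},\\
S_i=\av{r^2\rho\,\Phi^{2-i}m^i}\quad(i=0,1,2),\qquad I_i=\av{\Phi^{3-i}m^i}\quad(i=1,2,3).
\end{gather*}
The equation for $m$ and integration by parts give
\begin{gather}
\av{m\rho}=\tfrac{d-2}2U,\qquad\av{\Phi D\rho}=-\tfrac{d+2}2U,\qquad\av{mD\rho}=-Q-(d-2)U,\label{H1}\\
S_0=2I_2-2I_1,\qquad S_1=\tfrac12I_3+\tfrac{d-4}2I_2,\qquad S_2=\tfrac{2(d-3)}3I_3 .\label{H2}
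\end{gather}
By \eqref{P1} and \eqref{P2} with $w=1$, we have $\cM[r^{-2}]=2K-\frac{d-2}2U$. Hence
\begin{equation}\label{H3}
K\equiv\tfrac{d-2}4U,\qquad\av{z\cdot Du}\equiv-\tfrac d2(K-U)\equiv-\tfrac{d(d-6)}8U .
\end{equation}
Next we take $w=r^2\Phi$ and $w=r^2m$, for which
\[
\Delta(r^2\Phi)=2d\Phi-4m-r^2\rho,\qquad\Delta(r^2m)=(8-2d)m+6r^2\rho+r^2D\rho .
\]
This gives
\begin{equation}\label{H4}
\begin{aligned}
\Xi_1&:=-\av{r^2\Phi\,z\cdot(2Du+(d-4)u)}=K_1-\tfrac{d-4}2Q+2(d-4)U+2S_1-6S_0,\\
\Xi_2&:=\av{r^2m\,z\cdot u}=K_1+\tfrac{d-10}4Q+\tfrac{(d-2)(d-4)}2U-S_1 .
\end{aligned}
\end{equation}
Finally, $\Phi_{tr}=2j$ implies $-\av{r^3\Phi_tj}=\frac{d+2}4\av{r^2\Phi_t^2}\geq0$.

Let $\theta,\sigma,\lambda,\tau\geq0$ be parameters with $\kappa:=2\theta-1-\sigma\geq0$. In \eqref{Ia} we use
\[
6|z|^2\geq z\cdot Y-\tfrac1{24}|Y|^2,\qquad Y=-\lambda r^{-2}Du-\big(6(1-\theta)\Phi+\sigma m\big)u .
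\]
Dropping the nonnegative term with $\Phi_t$, we get
\begin{equation}\label{H5}
\cI-\theta\cM[\Phi]\geq\theta\,\Xi_1-(1-\theta+\sigma)\,\Xi_2+(2d-8-\lambda)\av{z\cdot Du}-\tfrac1{24}\av{r^2|Y|^2}.
\end{equation}
By \eqref{H1},
\begin{align*}
\av{r^2|Y|^2}={}&\lambda^2K-\lambda\sigma Q-\lambda\big(3(1-\theta)(d+2)+\sigma(d-2)\big)U\\
&+36(1-\theta)^2S_0+12(1-\theta)\sigma S_1+\sigma^2S_2 .
\end{align*}
The coefficient of $K_1$ in \eqref{H5} is $\kappa$, and $\av{m|Du+\tau u|^2}\geq0$ means that
\[
K_1\geq\tau Q+(d-2)\big(\tau-\tfrac12\tau^2\big)U .
\]
We insert this bound and \eqref{H3}, \eqref{H4} in \eqref{H5}. Up to a multiple of $\cM[r^{-2}]$, the right-hand side of \eqref{H5} is then at least $c_QQ+c_UU+\Sigma$, where
\begin{align*}
c_Q={}&-\tfrac12\theta(d-4)-\tfrac14(1-\theta+\sigma)(d-10)+\tfrac1{24}\lambda\sigma+\kappa\tau,\\
c_U={}&\tfrac18d(d-6)(\lambda-2d+8)-\tfrac1{96}(d-2)\lambda^2+(d-4)\big(2\theta-\tfrac12(1-\theta+\sigma)(d-2)\big)\\
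&+\tfrac1{24}\lambda\big(3(1-\theta)(d+2)+\sigma(d-2)\big)+\kappa(d-2)\big(\tau-\tfrac12\tau^2\big),\\
\Sigma={}&\big(1+\theta+\sigma-\tfrac12(1-\theta)\sigma\big)S_1-\big(6\theta+\tfrac32(1-\theta)^2\big)S_0-\tfrac1{24}\sigma^2S_2 .
\end{align*}
We choose the parameters as follows, and evaluate $\Sigma$ by \eqref{H2}.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cccc|c|cc|l}
d&\theta&\sigma&\lambda&\tau&\kappa&c_Q&c_U&\quad\Sigma\\\hline
7&\frac56&\frac12&12&3&\frac16&0&0&\frac1{144}(161I_3-957I_2+1452I_1)\\
8&1&\frac12&18&\frac{11}4&\frac12&0&\frac{29}{32}&\frac{175}{144}I_3-7I_2+12I_1\\
9&1&\frac14&24&3&\frac34&\frac1{16}&\frac{19}4&\frac{107}{96}I_3-\frac{51}8I_2+12I_1\\
\geq10&1&0&6(d-4)&\frac{d-4}2&1&0&\frac{(d-4)(d-6)}2&I_3+(d-16)I_2+12I_1
\end{array}
\]
In every row $c_Q\geq0$ and $c_U\geq0$. Since $u\neq0$, the $I_i$ are positive, and $I_2^2\leq I_1I_3$ by Cauchy--Schwarz. In the last row $\Sigma\geq I_3-6I_2+12I_1$. So $\Sigma>0$ follows from the four discriminant inequalities
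\[
957^2=915849<935088=4\cdot161\cdot1452,\qquad7^2<\tfrac{175}3,\qquad\big(\tfrac{51}8\big)^2<\tfrac{107}2,\qquad6^2<48 .\qedhere
\]
\end{proof}

\section{Existence and regularity of a critical element}

Throughout this section we suppose that Theorem \ref{main} is false. By Proposition \ref{lwp}, there is a radial solution $u$, bounded in $\Hc$ by some number $A$, with $\|u\|_{X([0,T_+))}=\infty$.

Let $\cA$ be the set of nonzero weak solutions $v$ on $(-\infty,0]$ which are bounded by $A$ and satisfy
\begin{equation}\label{past}
v_N(t)=i\int_{-\infty}^te^{i(t-t')\Delta}P_NF(v(t'))\,dt'\qquad\text{for all } t,N .
\end{equation}
By \eqref{dec}, the integral converges absolutely in $L^p$, and \eqref{past} is preserved under the limits of Lemma \ref{cpt}. Define
\[
A_c=\inf_{v\in\cA}\ \sup_{t\leq0}\|v(t)\|_{\Hc},
\]
and call $v\in\cA$ \emph{minimal} if it attains the infimum. By \eqref{dec} again, there is $C_0$ such that for all $v\in\cA$ and $L\geq1$,
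\begin{equation}\label{chain}
b(t,N)\leq C_0\sup\big\{b^*(t',N)^2:\ L^{-1}\leq N^2(t-t')\leq L\big\}+C_0L^{-1/2}.
\end{equation}
We fix $\eta_0=1/(2C_0)$.

\begin{lemma}\label{min}
There is a minimal $v\in\cA$ with $b_v(0,1)\geq\eta_0$.
\end{lemma}

\begin{proof}
We first show that $\cA$ is not empty. Take $(t_n,N_n)$ from Lemma \ref{conc}. We claim that $N_n^2t_n\to\infty$. Otherwise $T_+=\infty$ and $N_n\to0$ along a subsequence. Lemma \ref{pers} would then give $b_u(0,N_n')\gtrsim1$ with $N_n'\to0$, which is impossible for $u_0\in\Hc$.

So the rescalings of $u$ at $(t_n,N_n)$ converge along a subsequence to a nonzero weak solution on $(-\infty,0]$. Write \eqref{duh} for these rescalings with $t_0=-N_n^2t_n$. Each dyadic piece of the linear term tends to zero in $L^p$. If $N_n$ tends to $0$ or $\infty$, this holds because $u_0\in\Hc$. If $N_n$ is constant, it holds by dispersion. Hence the limit satisfies \eqref{past}.

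Letting $L\to\infty$ in \eqref{chain}, we see that $\sup b\geq2\eta_0$ for every element of $\cA$. We may therefore rescale a minimizing sequence so that $b(0,1)\geq\eta_0$, and apply Lemma \ref{cpt}.
\end{proof}

\begin{lemma}[A single scale]\label{one}
\begin{enumerate}
\item[$(1)$] Let $v_n$ be minimal with $\inf_nb_{v_n}(0,1)>0$. Along a subsequence, the following holds. For every $\varepsilon>0$ there are $\tau\leq0$ and $\phi\in\Hc$ with $\limsup_n\|v_n(\tau)-\phi\|_{\Hc}\leq\varepsilon$.
\item[$(2)$] If $v$ is minimal, $b_v(t,N)\geq\eta$ and $b_v(t,N')\geq\eta$, then $N\approx_\eta N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The limit $w$ given by Lemma \ref{cpt} belongs to $\cA$. So there is $\tau$ with $\|w(\tau)\|^2_{\Hc}\geq A_c^2-\varepsilon^2$. Since $v_n(\tau)\rightharpoonup w(\tau)$ and $\|v_n(\tau)\|_{\Hc}\leq A_c$, we can take $\phi=w(\tau)$.

(2) If this fails, we rescale at the larger frequency. We obtain minimal $v_n$ with $b_{v_n}(0,1)\geq\eta$ and $b_{v_n}(0,N_n)\geq\eta$, where $N_n\to0$. For each fixed $\tau$, \eqref{lip} gives $b_{v_n}(\tau,N_n)\geq\eta-o(1)$. For the $\tau$ of part (1), however, $b_{v_n}(\tau,N_n)\lesssim\varepsilon+o(1)$. This is a contradiction for small $\varepsilon$.
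\end{proof}

\begin{proposition}[Existence of a critical solution]\label{crit}
There are a weak solution $u_c$ on $\R$, a number $\eta_1>0$ and dyadic numbers $N(t)\geq\frac12$ such that $b_{u_c}(t,N(t))\geq\eta_1$ for all $t\in\R$. Every rescaling of $u_c$, restricted to $(-\infty,0]$, is minimal.
\end{proposition}

\begin{proof}
Let $v$ be as in Lemma \ref{min}, and fix $L_0$ with $C_0L_0^{-1/2}\leq\eta_0/4$. Starting from $(t_0,N_0)=(0,1)$, repeated use of \eqref{chain} gives points $(t_k,N_k)$ with
\[
b_v(t_k,N_k)\geq\eta_0,\qquad L_0^{-1}\leq N_k^2(t_k-t_{k+1})\leq L_0 .
\]
If the $t_k$ were bounded, Lemmas \ref{pers} and \ref{one}(2) would give $N_k\approx1$, and so $t_k-t_{k+1}\gtrsim1$, which is absurd. Hence $t_k\to-\infty$. By Lemma \ref{pers}, there are $\eta_1>0$ and $N(t)$ with $b_v(t,N(t))\geq\eta_1$ for all $t\leq0$. The same two lemmas show that
\begin{equation}\label{const}
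|t'-t|\leq LN(t)^{-2}\quad\Longrightarrow\quad N(t')\approx_LN(t).
\end{equation}
Taking $t'=0$, we see that $N(t)^2|t|\to\infty$ as $t\to-\infty$.

Fix an integer $n$ and a time $\tau_0<0$. Given $\tau_i$, choose, if possible, $\tau_{i+1}\leq0$ with
\[
|\tau_{i+1}-\tau_i|\leq nN(\tau_i)^{-2},\qquad N(\tau_{i+1})<\tfrac12N(\tau_i).
\]
Summing a geometric series gives $|\tau_i-\tau_0|\leq nN(\tau_i)^{-2}$, so $N(\tau_i)\approx_nN(\tau_0)$ by \eqref{const}. The process therefore stops at some time $T_n$. It satisfies $N(t)\geq\frac12N(T_n)$ whenever $|t-T_n|\leq nN(T_n)^{-2}$. If $\tau_0$ is chosen negative enough, then also $N(T_n)^2|T_n|\geq n$.

Let $u_c$ be a limit of the rescalings of $v$ at $(T_n,N(T_n))$. It is defined on $\R$, is bounded by $A_c$, and satisfies \eqref{past}. For each fixed $t$, the rescaled frequencies are eventually at least $\frac12$, and they are bounded by \eqref{const}. So they are constant along a subsequence, and this defines $N(t)$ for $u_c$.
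\end{proof}

\begin{proposition}[Regularity of the critical solution]\label{reg}
The solution $u_c$ belongs to $L^\infty(\R;H^k)$ for every $k$, and $\inf_t\|u_c(t)\|_{L^p}>0$.
\end{proposition}

\begin{proof}
In this proof we write $u=u_c$, and set $\delta=\frac1{20}$. Let $t_n$ be any sequence and $N_n=N(t_n)$. By Lemma \ref{one}(1), along a subsequence and for every $\varepsilon>0$, there are $\tau$ and $\phi$ such that
\begin{equation}\label{prof}
\limsup_n\big\|u(\tau_n)-N_n^\alpha\phi(N_n\,\cdot)\big\|_{\Hc}\leq\varepsilon,\qquad\tau_n=t_n+\tau N_n^{-2}.
\end{equation}

\medskip\noindent{\bf Step 1: no outgoing radiation.} Take $t_n\to+\infty$. Then $\tau_n\to+\infty$, since $N_n\geq\frac12$. We may assume that $N_n$ is constant or tends to infinity. In either case \eqref{prof} gives
\[
\limsup_n\|e^{i(t-\tau_n)\Delta}u_N(\tau_n)\|_{L^p}\lesssim_N\varepsilon .
\]
As $\varepsilon$ is arbitrary, \eqref{duh} and \eqref{dec} yield
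\[
u_N(t)=-i\int_t^\infty e^{i(t-t')\Delta}P_NF(u(t'))\,dt' .
\]
The partial integrals here and in \eqref{past} are bounded in $L^2$, so they converge weakly in $L^2$. We pair the two formulas. With $G=F(u)-F(u_{\leq N/16})$, we obtain
\begin{equation}\label{dd}
x_N^2\leq\int_0^\infty\tau\,\Gamma_N(\tau)\,d\tau,\qquad\Gamma_N(\tau)=\sup_t\big|\big(G(t+\tau),e^{i\tau\Delta}P_N^2G(t)\big)_{L^2}\big| .
\end{equation}

\medskip\noindent{\bf Step 2: low frequencies.} Let $B(N)=\sup_tb(t,N)$ and $B^*(N)=\sup_tb^*(t,N)$. Since $N(t)\geq\frac12$, Lemma \ref{one}(2) shows that both tend to zero as $N\to0$. By \eqref{chain}, $B\leq C_0(B^*)^2$. So there is $M_0$ with $B(M)\leq\frac12B^*(M)$ for $M\leq M_0$. We also have $\min(M/N,N/M)^{1/8}B^*(M)\leq B^*(N)$. It follows that
\[
B^*(N)\leq\max\big(\tfrac12B^*(N),\,C(N/M_0)^{1/8}\big),\qquad\text{and hence}\quad B(N)\lesssim N^{1/8}.
\]
Interpolation between $L^p$ and $L^2$, together with $s_c\geq\frac32$, gives
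\begin{equation}\label{interp}
\|u_N(t)\|_{[\kappa]}\lesssim N^{\alpha-\kappa}B(N)^{5/7}\qquad\text{for } |\kappa-\alpha|\leq\tfrac14 .
\end{equation}
Thus $\|u(t)\|_{[\alpha+\delta]}\lesssim1$, and $\|G\|_{[d/2+2+2\delta]}\lesssim y_N$ by \eqref{tri}. By \eqref{disp} and Bernstein's inequality,
\begin{equation}\label{G1}
\Gamma_N(\tau)\lesssim\min(N^2,\tau^{-1})^{2+2\delta}\,y_N^2 .
\end{equation}
Now \eqref{dd} gives $x_N\lesssim N^{2\delta}y_N$. By Lemma \ref{basic}, $\sum x_N<\infty$ and $\|u(t)\|_{L^2}$ is constant.

\medskip\noindent{\bf Step 3: $N(t)$ is bounded.} Suppose that $N(t_n)\to\infty$. Then \eqref{prof} gives $\limsup_n\|u_N(\tau_n)\|_{L^2}\lesssim\varepsilon N^{-s_c}$ for each $N$. By conservation of mass and dominated convergence,
\[
\|u(0)\|_{L^2}\lesssim\sum_N\min(x_N,\varepsilon N^{-s_c}).
\]
Letting $\varepsilon\to0$ gives $u(0)=0$, a contradiction. So $N(t)\approx1$, and $\inf_t\|u(t)\|_{L^p}>0$.

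\medskip\noindent{\bf Step 4: high frequencies.} Now $B(N)\to0$ also as $N\to\infty$, and the argument of Step 2 gives $B(N)\lesssim N^{-1/8}$. By \eqref{interp}, $\|u(t)\|_{[\alpha-\delta]}\lesssim1$. Hence
\begin{equation}\label{G2}
\Gamma_N(\tau)\lesssim\tau^{-2+2\delta}y_N^2 .
\end{equation}
For intermediate times we use spatial decay. Since $u$ is radial and bounded in $H^1$, we have $|u_{\leq N/16}|\lesssim r^{-(d-1)/2}$ and $\Phi(u)\lesssim r^{-3}$ for $r\geq1$. Write
\[
G=\Phi(u)\,u_{>N/16}+\big(\Phi(u)-\Phi(u_{\leq N/16})\big)u_{\leq N/16},
\]
and note that $\|\Phi(u)-\Phi(u_{\leq N/16})\|_{[d/2+2-\alpha]}\lesssim y_N$. For $R\geq1$, H\"older's inequality gives
\[
\|G\|_{[d/2+2]}\lesssim y_N,\qquad\|1_{|x|>R}\,G\|_{[d/2+2]}\lesssim R^{-1}y_N .
\]
Let $N$ be large, $R=N^{1/4}$ and $\tau\geq N^{-1/2}$. Then $R\ll N\tau$. By nonstationary phase, the kernel of $e^{i\tau\Delta}P_N^2$ is $O_k(N^d(N^2\tau)^{-k})$ for every $k$ when both of its variables lie in the ball of radius $R$. In the other contributions to $\Gamma_N$, one factor $G$ is restricted to $|x|>R$, and we use \eqref{disp} with $\vartheta=2$. Thus
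\begin{equation}\label{G3}
\Gamma_N(\tau)\lesssim N^{-1/4}\tau^{-2}y_N^2\qquad\text{for } \tau\geq N^{-1/2}.
\end{equation}
In \eqref{dd} we use \eqref{G2} for $\tau<N^{-1/2}$, \eqref{G3} for $N^{-1/2}\leq\tau\leq N$, and \eqref{G1} for $\tau>N$. This gives $x_N\lesssim N^{-\delta/2}y_N$ for $N\geq1$. By iteration, $x_N\lesssim_kN^{-k}$ for $N\geq1$ and every $k$.
\end{proof}

\section{Rigidity theorem}

We now combine Section 3 with a time average.

\begin{theorem}\label{rig}
Assume {\rm(H)} or {\rm(S)}. Let $u$ be a radial solution on $[0,\infty)$ which is bounded in $H^k$ for every $k$. Then
\[
\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{L^p}\,dt=0 .
\]
\end{theorem}

By the equation, $u\in C^1_tH^\infty$. Let $\mathcal K$ be the closure of $\{u(t):t\geq0\}$ in $C^\infty_{\rm loc}(\R^d)$. It is a compact metric space, and a bounded set of radial functions in $H^\infty$. Let $\mu$ be any weak limit point, as $T\to\infty$, of the probability measures $\frac1T\int_0^T\delta_{u(t)}\,dt$ on $\mathcal K$. We write $\E$ for integration with respect to $\mu$, and again denote the variable by $u$.

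By Strauss's inequality, the integrals defining $\|u\|_{L^p}$, $\Phi$, $\Phi_t$, $n$ and $n_t$ have uniformly small tails on $\mathcal K$. So $\|u\|_{L^p}$ is continuous on $\mathcal K$, and so are $\cI_\psi$ and $\cM_\psi[\Psi]$ for $\psi\in C_0^\infty(0,\infty)$ and admissible $\Psi$. By Lemma \ref{vir}, the last two are time derivatives of bounded quantities. Therefore
\begin{equation}\label{mean}
\E\,\cI_\psi=0,\qquad\E\,\cM_\psi[\Psi]=0\qquad\text{for }\psi\in C_0^\infty(0,\infty).
\end{equation}
This includes $\Psi=1$, since $\cM_\psi[1]=\cM_{r^2\psi}[r^{-2}]$. To pass to $\psi=r^a$ we need decay in the mean.

\begin{lemma}\label{decay}
For $1\leq a<d$, we have $\E\,\cN_a<\infty$.
\end{lemma}

\begin{proof}
We first treat $\cN_a'$. If $a\leq3$, it is bounded on $\mathcal K$, because $d\geq5$ and $\mathcal K$ is bounded in $H^\infty$. Let $a>3$, and put $f=r^{(d-1)/2}u$. Integration by parts turns $\E\,\cM_\psi[1]=0$ into
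\begin{equation}\label{mor}
\E\int_0^\infty\Big(2\psi'|f'|^2+\Big(\frac{(d-1)(d-3)}{2r^3}\psi-\frac12\psi'''\Big)|f|^2\Big)dr=-\E\av{\psi\Phi_r\rho}.
\end{equation}
By a cutoff argument and the $H^1$ bound, \eqref{mor} extends to the weights
\[
\psi=r^{a-2}\big(1+(r/L)^\varepsilon\big)^{-(a-3)/\varepsilon},\qquad L\geq1,\quad0<\varepsilon<1,
\]
which grow linearly at infinity. The function $\beta=D\psi/\psi$ takes values in $[1,a-2]$. Moreover $D\beta$ and $D^2\beta$ are $O(\varepsilon)$, uniformly in $L$. Hence $r^3\psi'''/\psi=\beta(\beta-1)(\beta-2)+O(\varepsilon)$. Expanding $\int\psi'|f'+\frac{\beta-2}{2r}f|^2dr\geq0$ gives
\[
\int2\psi'|f'|^2dr\geq\int\Big(\frac12\beta(\beta-2)^2-O(\varepsilon)\Big)\frac\psi{r^3}|f|^2dr .
\]
So the left-hand side of \eqref{mor} is at least
\[
\frac12\,\E\Big\langle\big((d-1)(d-3)-\beta(\beta-2)-O(\varepsilon)\big)\frac\psi{r^3}\rho\Big\rangle\gtrsim\E\av{\psi r^{-3}\rho},
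\]
once $\varepsilon$ is fixed small enough. The right-hand side is $\lesssim\E\av{\psi r^{-1}\Phi\rho}$. In case (H) this follows from $|D\Phi|\lesssim\Phi$, and in case (S) from an integration by parts. Since $\Phi\lesssim(1+r)^{-3}$, the contribution of large $r$ can be absorbed on the left. Thus $\E\av{\psi r^{-3}\rho}$ is bounded uniformly in $L$, and by \eqref{mor} so is $\E\int\psi'|f'|^2dr$. Letting $L\to\infty$ gives $\E\,\cN_a'<\infty$.

For the term with $z$, take $\psi=r^a(1+r/L)^{1-a}$. The quantity $\cN_1$ is bounded on $\mathcal K$, so Lemma \ref{dom} extends $\E\,\cI_\psi=0$ to this weight. We have $\psi'\approx\psi/r$ and $|\psi''|\lesssim\psi/r^2$, uniformly in $L$. The bounds in the proof of Lemma \ref{dom} give
\[
\E\av{\psi r^{-1}|z|^2}\lesssim\E\av{\psi r^{-3}|z|(|u|+|Du|)}+\E\,\cN_a' .
\]
By Cauchy--Schwarz, $\E\av{\psi r^{-1}|z|^2}\lesssim\E\,\cN_a'$. We let $L\to\infty$.
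\end{proof}

\begin{proof}[Proof of Theorem \ref{rig}]
Take $a$ and $\Psi$ from Proposition \ref{coer}. Apply \eqref{mean} to $r^a$ multiplied by smooth dyadic cutoffs at $0$ and $\infty$. By Lemmas \ref{dom} and \ref{decay} and dominated convergence,
\[
\E\big(\cI-\cM[\Psi]\big)=0 .
\]
We have $\cN_a(u)<\infty$ for $\mu$-almost every $u$. For such $u$, Proposition \ref{coer} shows that the integrand is positive unless $u=0$. So $\mu$ is the Dirac mass at $0$. This holds for every limit point $\mu$, and $\|u\|_{L^p}$ is continuous on $\mathcal K$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem were false, Propositions \ref{crit} and \ref{reg} would give a global radial solution, bounded in every $H^k$, with $\inf_t\|u_c(t)\|_{L^p}>0$. This contradicts Theorem \ref{rig}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate. In part (2), the solution is bounded in $\Hc$, so it is global and scatters. Hence the scale-invariant norm $\|u(t)\|_{L^{d/\alpha}}$ tends to zero. By precompactness, $\|u(t)\|_{\Hc}\to0$. The small data bound of Proposition \ref{lwp}, applied at large times, now gives $u=0$.
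\end{proof}

\end{document}
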